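\documentclass[10pt, reqno]{article}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb, titlesec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\titleformat{\section}[block]{\scshape\filcenter}{\thesection.}{3pt}{}
\titleformat{\subsection}[block]{\scshape\filcenter}{\thesubsection.}{3pt}{}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}

\title{\large\textbf{PLANARITY OF NECKS AND STABLE COLLAPSE IN LAGRANGIAN MEAN CURVATURE FLOW}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an optimal planarity estimate for necks in Lagrangian mean curvature flow in $\C^n$. It follows that cylindrical singularities are never isolated, and that the closed Lagrangians which collapse onto an isotropic submanifold through cylindrical singularities form a nonempty open set.
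\end{abstract}

\section{Introduction}

This paper concerns the singularities of Lagrangian mean curvature flow that survive perturbation of the initial data. For hypersurfaces, Huisken's theorem \cite{Hui84} provides an open set of initial data whose flow is understood until it disappears. Mean curvature flow preserves the Lagrangian condition \cite{Smo96}, but a round sphere of dimension $n\ge 2$ is not Lagrangian. One is therefore led to ask whether any open set of closed Lagrangians admits such a description and, in particular, whether any Type I singularity is stable in the Lagrangian class.

We first recall what is known. There are no Type I singularities when the Maslov class vanishes \cite{Wan01},\cite{Nev07}. Neves \cite{Nev13} showed that singularities nevertheless occur robustly, and Lotay, Schulze and Sz\'ekelyhidi \cite{LSS22} analyzed those modeled on a pair of planes. Monotone Lagrangians were studied in \cite{GSSZ07}, and Evans \cite{Eva22} described the collapse of equivariant Chekanov tori in $\C\mathbb{P}^2$. Neves \cite{Nev11} asked for a condition on a torus in $\C^2$ under which the flow becomes extinct and, after rescaling, converges to the Clifford torus. However, Evans, Lotay and Schulze \cite{ELS20} proved that the Clifford torus is unstable even under Hamiltonian perturbations. To our knowledge, no stable Type I singularity has been found. We show that collapse along the cylinder $S^1\times\R^{n-1}$ is one.

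One of our estimates is modeled on the planarity estimate of Naff \cite{Naf22}. He considered the tensor
\[
\hat A:=A-\frac{\langle A,H\rangle}{|H|^2}H
\]
and observed that $|\hat A|^2$ obeys a strictly better differential inequality than $|H|^2$ does. Under a pinching condition $|A|^2<c_n|H|^2$, the maximum principle then breaks scale invariance and gives $|\hat A|^2\le C|H|^{2-\sigma}$, so that blow-ups have codimension one. Recent extensions include \cite{Lyn26} and \cite{Cho26}. A Lagrangian cylinder has $|A|^2=|H|^2$ and lies outside all of these pinching conditions. We will see that Naff's mechanism reappears once $|\hat A|^2$ is averaged over the cross-sections of a neck. Planarity is much stronger for Lagrangians than in general, and together with the evolution of symplectic area it determines the singularity.

We now fix the setting. Let $n\ge2$ and let $L_t=F_t(L)\subset\C^n$, $t\in[0,T_*)$, be a maximal mean curvature flow of closed, immersed Lagrangians. For an affine isotropic $(n-1)$-plane $P$, let $Z_r(P)$ be the Lagrangian cylinder of radius $r$ with axis $P$. Up to a unitary motion, that is, an element of $U(n)\ltimes\C^n$, it is $\{|z|=r\}\times\R^{n-1}\subset\C\times\C^{n-1}$. The \emph{action} of a loop is the integral over it of the Liouville form $\lambda=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$.

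\begin{definition}\label{neck}
Let $R\ge10$. We say $L_t$ is a \emph{$(\delta,R)$-neck of radius $r$ at $q$} if there are an axis $P$ with $\dist(q,P)\le 2r$ and a normal field $V$ on $Z_r(P)\cap B_{(R+1)r}(q)$ such that:
\begin{enumerate}
\item[(i)] $\sum_{k\le4}r^{k-1}|\nabla^kV|\le\delta$;
\item[(ii)] $F_t$ maps $F_t^{-1}(B_{Rr}(q))$ diffeomorphically onto $\operatorname{graph}(V)\cap B_{Rr}(q)$;
\item[(iii)] the cross-sectional circles of this graph have action $\pi r^2$.
\end{enumerate}
An \emph{$\varepsilon$-neck} is an $(\varepsilon,1/\varepsilon)$-neck.
\end{definition}

Condition (iii) only normalizes the radius. Our main result is the following.

\begin{theorem}\label{main}
There are $\varepsilon=\varepsilon(n)>0$ and $C=C(n)$ with the following property. Suppose $L_0$ is an $\varepsilon$-neck of radius $r_0$ at $q_0$. Put $T=r_0^2/2$ and $r(t)=\sqrt{2(T-t)}$. Then $T_*\le T$, and for $\frac34T\le t<T_*$ we have
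\[
|\hat A|\le C/r_0\quad\text{and}\quad \tfrac12\le r(t)|H|\le2\qquad\text{on }L_t\cap B_{10nr_0}(q_0).
\]
Moreover, for every $\sigma\in(0,1)$, $L_t$ is a $\big(C(n,\sigma)(r(t)/r_0)^\sigma,10\big)$-neck of radius $r(t)$ at each of these points.
\end{theorem}

The bound on $\hat A$ has the best possible order. On a product of circles with a unique smallest radius, $|\hat A|$ tends to a positive constant while $|H|\to\infty$.

A point $q$ is \emph{singular} if $|A|$ is unbounded near $(q,T_*)$. It is \emph{cylindrical} if some sequence of parabolic rescalings about $(q,T_*)$ converges smoothly, with multiplicity one, to a shrinking $S^k\times\R^{n-k}$ with $1\le k\le n$.

\begin{theorem}\label{collapse}
Suppose $L$ is connected.
\begin{enumerate}
\item[(a)] Near a cylindrical point, the singular set is an isotropic submanifold of dimension $n-1$, of class $C^{1,\sigma}$ for all $\sigma<1$. All its points there are cylindrical with $k=1$, and $2(T_*-t)|H|^2\to1$ uniformly.
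\item[(b)] All singular points are cylindrical if and only if, at some time, $L_t$ is an $\varepsilon$-neck at each of its points. In that case $F_t$ converges uniformly to a map onto a closed isotropic submanifold $\Gamma^{n-1}$, the manifold $L$ is a circle bundle over $\Gamma$, and the fiber has action $2\pi T_*$ at time zero.
\item[(c)] The initial immersions described in (b) form a $C^\infty$-open set of Lagrangian immersions.
\end{enumerate}
\end{theorem}

The open set in (c) contains the product tori just mentioned. For small $a>0$ it also contains the monotone Chekanov tori $\{(\zeta e^{i\alpha},\zeta e^{-i\alpha}):|\zeta-1|=a,\ \alpha\in\R\}\subset\C^2$ of \cite{Che96}, which are $\varepsilon$-necks everywhere. The Clifford class behaves differently.

\begin{corollary}\label{clifford}
If $L_0$ is Hamiltonian isotopic to a Clifford torus $S^1(a)\times\dots\times S^1(a)$ and the flow remains embedded, then it has a singular point which is not cylindrical.
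\end{corollary}

These conclusions contrast with the hypersurface case. There, cylindrical singularities have canonical neighborhoods which may contain caps \cite{CHHW22},\cite{BL25}, and generically they are isolated \cite{SX26},\cite{DHS26}. The closest results in higher codimension are those of Colding and Minicozzi. They proved that ancient flows with a cylindrical blow-down are hypersurface flows \cite{CM20} and that cylindrical tangent flows are unique \cite{CM19}. We do not use these results. The scheme of improving a neck from one scale to the next is modeled on Brendle and Choi \cite{BC19}, and the weighted blow-up argument in Section 4 follows Simon \cite{Sim97}.

Two things are not proved here. We do not classify all stable singularities, and in particular we do not identify those in Corollary \ref{clifford}. Nor do we show that a single cylindrical point forces total collapse: the submanifold in (a) might end at a singular point of another type.

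The paper is organized as follows. Section 2 collects basic facts about necks and derives Theorem \ref{collapse} and Corollary \ref{clifford} from Theorem \ref{main}. Section 3 computes the evolution of the averaged planarity defect. Section 4 proves Theorem \ref{main}.

There is a parallel with the K\"ahler--Ricci flow on projective bundles \cite{SSW13}. In both settings the size of a collapsing fiber is a cohomological quantity, so it is the same for every fiber and decreases linearly in time.

\section{Notation and Preliminaries on Lagrangian Necks}

Constants denoted by $C$ depend only on $n$ unless indicated otherwise. Let $\theta$ be the Lagrangian angle, so that $H=J\nabla\theta$. For a loop $\gamma$ in $L$, the action depends only on the homology class of $\gamma$, and
\begin{equation}\label{action}
\frac{d}{dt}\int_\gamma F_t^*\lambda=-\int_\gamma d\theta .
\end{equation}
For the cross-section of a neck the right side is $-2\pi$. Thus, if this class has action $\pi r(t)^2$ at one time, where $r(t)=\sqrt{2(T-t)}$, it does so at all times. From now on $T$ is fixed and we consider times $t<\min\{T,T_*\}$. Note that $r'=-1/r$. For $q\in L_t$ define the \emph{excess}
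\[
E(q,t):=\inf\{\delta: L_t\text{ is a }(\delta,10)\text{-neck of radius }r(t)\text{ at }q\}\in[0,\infty].
\]
Since $|F-q|^2+2nt$ solves the heat equation, for $s<t$ we have
\begin{equation}\label{reach}
\dist(q,L_s)\le\sqrt n\,r(s)\qquad\text{for all }q\in L_t .
\end{equation}

Where $H\ne0$, define
\[
c:=F+\frac{H}{|H|^2},\qquad \Pi^0:=\{X\in TL:X\perp JH\},\qquad \Pi:=c+\Pi^0 .
\]
Thus $\Pi$ is an affine isotropic $(n-1)$-plane, and on a cylinder it is the axis. We measure linear subspaces by their orthogonal projections.

\begin{lemma}\label{jets}
On a $(\delta,10)$-neck of radius $r$ with axis $P$ parallel to the subspace $P^0$, and with $\delta\le\delta(n)$, we have
\[
r^{-1}\dist(c,P)+|\Pi^0-P^0|+\big|r|H|-1\big|+r|\hat A|+r|\partial_tc|+r^2|\partial_t\Pi^0|\le C\delta .
\]
\end{lemma}
\begin{proof}
By the evolution equations, $\partial_tc$ and $\partial_t\Pi^0$ are smooth functions of the $4$-jet of $L_t$. So every term is the norm of a smooth function of the $4$-jet, and all of them vanish on $Z_r(P)$.
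\end{proof}

In particular, where the excess is small, points move with speed at most $2/r(t)$. They therefore travel a distance at most $2r(s)$ after time $s$.

\begin{lemma}[A common axis]\label{axis}
Let $R\ge10$, $q=F(p,t)$ and $r=r(t)$. Suppose $r(s_0)=Rr$ for some $s_0\ge0$, and $E\le\delta\le(CR^2)^{-1}$ on $L_s\cap B_{20Rr}(q)$ for all $s\in[s_0,t]$. Then for these $s$, $L_s\cap B_{2Rr}(q)$ is a single normal graph over $Z_{r(s)}(\Pi(p,t))$, with $\sum_{k\le4}r(s)^{k-1}|\nabla^kV|\le CR^2\delta$. In particular, $L_t$ is a $(CR^2\delta,R)$-neck at $q$.
\end{lemma}
\begin{proof}
Scale so that $r=1$, and put $P=\Pi(p,t)$. Suppose $F(p',s)\in B_{5R}(q)$. Then $F(p',s_0)\in B_{7R}(q)$ and $F(p,s_0)\in B_{2R}(q)$, so both points lie on one neck of radius $R$. Apply Lemma \ref{jets} on this neck, and then integrate its bounds for $\partial_tc$ and $\partial_t\Pi^0$ along both trajectories. This shows that $\Pi(p',s)$ is within $CR^2\delta$ of $P$ in $B_{20R}(q)$. The same is then true of the axis of the neck at $F(p',s)$, so that neck is a graph over $Z_{r(s)}(P)$ with the stated bound. By Definition \ref{neck}(ii), these graphs agree on overlaps. By connectedness, they cover $Z_{r(s)}(P)\cap B_{4R}(q)$.
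\end{proof}

We use two results of Chen and Yin \cite{CY07}, both valid in any codimension. The first is uniqueness of complete flows with bounded second fundamental form. The second is pseudolocality: there is $\kappa=\kappa(n)>0$ such that if $L_s\cap B_\ell(q)$ is a single graph of slope at most $\kappa$ with $|A|\le1/\ell$, then $|A|\le1/(\kappa\ell)$ on $L_t\cap B_{\kappa\ell}(q)$ for $0\le t-s\le\kappa^2\ell^2$.

\begin{lemma}[Short-time persistence]\label{short}
Given $\delta>0$ and $R\ge10$, there is $\varepsilon_1>0$ with the following property. Suppose $L_s$ is an $\varepsilon_1$-neck of radius $r(s)$ at $q$, and let $t\ge s$ satisfy $r(t)\ge r(s)/R$. Then $|A|\le C(n,R)/r(s)$ on $L_t\cap B_{Rr(s)}(q)$. If also $r(t)\le r(s)/2$, then $E\le\delta$ on this set, and $L_t$ meets $B_{4r(s)}(q)$.
\end{lemma}
\begin{proof}
Scale so that $r(s)=1$ and take a sequence of flows with $\varepsilon_1\to0$. Pseudolocality and \eqref{reach} bound the curvature for a definite time on balls whose radii tend to infinity. The speed is then bounded as well, so no other sheet enters these balls. By interior estimates and uniqueness, the flows converge to the shrinking cylinder, smoothly for $t>s$. Finitely many repetitions, their number depending only on $n$ and $R$, reach the time at which $r=1/R$. Condition (iii) of Definition \ref{neck} follows from \eqref{action}.
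\end{proof}

We now give the applications of Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{collapse}]
\emph{Step 1.} Assume the hypotheses of Theorem \ref{main}, with $r_0=1$ and $T_*=T$. We show that the conclusions of (a) hold in $B_{5n}(q_0)$. Fix $\sigma<1$, and allow constants to depend on $\sigma$.

A point $F(p,t)\in B_{8n}(q_0)$ with $t\ge\frac34T$ stays in $B_{10n}(q_0)$ and converges to a limit $F_T(p)$, with $|F(p,t)-F_T(p)|\le2r(t)$. In $B_{6n}(q_0)$, the singular set $\Gamma$ consists exactly of these limits. For small $r=r(t)$, integrating Lemma \ref{jets} gives
\begin{equation}\label{limit}
|c(p,t)-F_T(p)|\le Cr^{1+\sigma},\qquad |\Pi^0(p,t)-\Pi^0(p,T)|\le Cr^\sigma ,
\end{equation}
where $\Pi^0(p,T)$ denotes the limit of $\Pi^0(p,t)$.

Let $q=F_T(p)$. Every point of $\Gamma\cap B_{3r}(q)$ is the limit of a point of the neck at $F(p,t)$. The centers $c$ of points of this neck lie within $Cr^{1+\sigma}$ of $\Pi(p,t)$, and they come this close to every point of $\Pi(p,t)\cap B_{3r}(q)$. By \eqref{limit}, $\Gamma$ and the plane $q+\Pi^0(p,T)$ are therefore within Hausdorff distance $Cr^{1+\sigma}$ of each other in $B_{3r}(q)$. A locally closed set with this property at all its points and all small scales is a $C^{1,\sigma}$ submanifold \cite[Proposition 9.1]{DKT01}. Its tangent planes $\Pi^0(p,T)$ are isotropic. By Lemma \ref{axis} and \eqref{limit}, the rescalings about $(q,T)$ converge to the cylinder with axis $T_q\Gamma$. Finally, $r|H|\to1$ by Lemma \ref{jets}.

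\emph{Step 2: proof of (a).} The limiting cylinder is Lagrangian. If $k\ge2$, any two vectors in its $(n+1)$-dimensional span would be tangent at a common point, and the span would be isotropic, which is impossible. So $k=1$. The plane of the circle is orthogonal to the axis $P$ and to $JP$, so the cylinder is some $Z_r(P)$. Hence at some time $s$, $L_s$ is an $\varepsilon$-neck at $q$, say of radius $r'$. Theorem \ref{main} gives $T_*\le T:=s+r'^2/2$. If $T_*<T$, then Theorem \ref{main} and Lemma \ref{short} would bound $|A|$ near $(q,T_*)$. So $T_*=T$, and Step 1 applies.

\emph{Step 3: proof of (b).} Suppose $L_s$ is an $\varepsilon$-neck everywhere. Overlapping necks have homologous cross-sections, so all the radii agree and define the same $T$. By \eqref{reach}, Lemma \ref{short} and Theorem \ref{main}, the curvature is bounded on $[s,t]$ for every $t<T$, uniformly up to $T_*$ if $T_*<T$. Hence $T_*=T$, and Step 1 applies at every singular point.

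Conversely, suppose all singular points are cylindrical, and let $\Gamma$ be the compact singular set. Let $U$ be the set of $p\in L$ for which $F(p,t)$ has a limit point in $\Gamma$ as $t\to T_*$. By Step 1, $U$ is open and nonempty. If $p\notin U$, then $F(p,t)$ eventually keeps a positive distance from $\Gamma$. The speed is bounded in that region, so the same holds for points near $p$. Thus $U$ is also closed, and $U=L$. By compactness, $F_t$ converges uniformly to a map onto $\Gamma$ and $E\to0$ uniformly. Lemma \ref{axis} shows that, for any $\varepsilon'>0$, $L_t$ is an $\varepsilon'$-neck everywhere when $t$ is close to $T_*$.

Let $\Pr$ be a $C^1$ retraction of a neighborhood of $\Gamma$ onto $\Gamma$. By \eqref{limit}, $\Pr\circ F_t:L\to\Gamma$ is a submersion for $t$ close to $T_*$. Each fiber lies in one neck, on which $\Pr$ is $C^1$-close at scale $r(t)$ to a linear projection onto the axis. So each fiber is a single circle, homotopic to the cross-section. Its initial action is $2\pi T_*$ by \eqref{action}.

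\emph{Step 4: proof of (c).} Choose a time at which $L_t$ is an $\frac\varepsilon2$-neck everywhere. Flows with nearby Lagrangian initial data exist up to that time and are then $\varepsilon$-necks everywhere, with a slightly different radius. Now apply (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{clifford}]
Suppose all singular points are cylindrical. By \eqref{action}, a class of Maslov index $\mu$ has action $\frac\pi2\mu(a^2-2t)$. So $r(t)^2=a^2-2t$, and the embedded Lagrangians $\tilde L_t=L_t/r(t)$ form an exact, hence Hamiltonian, isotopy. For a monotone torus, the mod $2$ count of holomorphic discs of Maslov index $2$ through a point, in a given class, is a Hamiltonian invariant \cite{EP97}. For the Clifford torus it is nonzero in each of the $n$ coordinate classes \cite{Cho04}. By Gromov compactness, $\tilde L_t$ therefore bounds holomorphic discs of area $\pi$ in $n$ distinct classes of $H_1(L)$.

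For $t$ near $T_*$, $\tilde L_t$ is everywhere an arbitrarily good neck of radius one. By the monotonicity lemma for holomorphic curves with Lagrangian boundary \cite{Sik94}, each of these discs has area at least $1/C$ in every unit ball centered on it. Its diameter is thus at most $C$, so its boundary lies in one neck. Since the action of the boundary is $\pi$, it represents the class of the fiber. This contradicts $n\ge2$.
\end{proof}

\section{Evolution of the Averaged $|\hat A|^2$}

Take the axis to be $\{0\}\times\R^{n-1}$, and write a normal graph $V=(u,y)$ over the shrinking cylinder as
\[
(\vartheta,x)\mapsto\big((r+u)e^{i\vartheta},\,x+iy\big),\qquad (\vartheta,x)\in S^1\times\R^{n-1},
\]
where $r=r(t)$, $u$ is a scalar, and $y$ takes values in $\R^{n-1}$. With $\Delta=r^{-2}\partial_\vartheta^2+\Delta_x$, the flow becomes
\begin{equation}\label{system}
(\partial_t-\Delta)u=r^{-2}u+\mathcal N_u,\qquad(\partial_t-\Delta)y=\mathcal N_y .
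\end{equation}
Here $\mathcal N$ is a smooth function of $(V,\nabla V,\nabla^2V)$ which vanishes to second order at $V=0$. Only the principal component $u$ sees the potential $r^{-2}=|H|^2$. If $\sum_{k\le4}r^{k-1}|\nabla^kV|\le e$ with $e$ small, then
\begin{equation}\label{error}
\sum_{k\le2}r^{k+1}|\nabla^k\mathcal N|\le Ce^2 .
\end{equation}
The Lagrangian condition and Definition \ref{neck}(iii) read
\begin{equation}\label{constraints}
(r+u)\,du\wedge d\vartheta+\sum_jdx_j\wedge dy_j=0,\qquad \int_{S^1}(2ru+u^2)\,d\vartheta=0 .
\end{equation}
The second identity shows that the mean $\bar u$ of $u$ over a cross-section is $O(e^2r)$.

To first order, the axial entries of $\hat A$ are $\nabla_x^2y$ and the mixed entries are $r^{-1}\partial_\vartheta\nabla_xy$. The remaining entry is determined by these, because $\hat A$ is traceless. Hence
\begin{equation}\label{hatA}
|\hat A|\le C\big(|\nabla_x^2y|+r^{-1}|\partial_\vartheta\nabla_xy|\big)+Ce^2r^{-1}.
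\end{equation}
We average these entries and add a term measuring the roundness of the cross-section:
\[
G(x,t):=\int_{S^1}\Big(|\nabla_x^2y|^2+2r^{-2}|\partial_\vartheta\nabla_xy|^2+r^{-4}(u_{\vartheta\vartheta}+u)^2\Big)\,d\vartheta .
\]

\begin{proposition}[Evolution of $G$]\label{evolution}
If $V$ solves \eqref{system} with $\mathcal N=0$ and $\bar u=0$, then $(\partial_t-\Delta_x)G\le0$. For a Lagrangian flow satisfying \eqref{error} and \eqref{constraints}, with $e$ as above,
\begin{equation}\label{Gineq}
(\partial_t-\Delta_x)G\le Ce^3r^{-4}.
\end{equation}
\end{proposition}
\begin{proof}
Suppose first that $\mathcal N=0$. Put $w=\partial_\vartheta\nabla_xy$ and $v=u_{\vartheta\vartheta}+u$. Then $\nabla_x^2y$ and $w$ solve the heat equation, and $(\partial_t-\Delta)v=r^{-2}v$. Using $r'=-1/r$ and integrating by parts in $\vartheta$, we obtain
\begin{align*}
(\partial_t-\Delta_x)\int|\nabla_x^2y|^2&\le0,\\
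(\partial_t-\Delta_x)\int r^{-2}|w|^2&\le2r^{-4}\int\big(|w|^2-|w_\vartheta|^2\big),\\
(\partial_t-\Delta_x)\int r^{-4}v^2&\le r^{-6}\int\big(6v^2-2v_\vartheta^2\big).
\end{align*}
The second right-hand side is nonpositive because $w$ has mean zero. The function $v$ has mean $\bar u$ and no Fourier modes of order $\pm1$. So $\int v_\vartheta^2\ge4\int(v-\bar u)^2$, and the third right-hand side is at most $12\pi r^{-6}\bar u^2$. This proves the first claim.

In general, the last term is $O(e^4r^{-4})$. By \eqref{error}, $\mathcal N$ contributes at most $C\sqrt G\,e^2r^{-3}$, and $\sqrt G\le Ce/r$.
\end{proof}

So $G$ is essentially a subsolution of the heat equation, whereas $|H|^2=r^{-2}$ grows. This is the counterpart of the inequality in \cite{Naf22}.

It remains to see how $G$ depends on the axis. The linearization of \eqref{constraints} says that $ru\,d\vartheta-y\cdot dx$ is closed and has no period, so it equals $d\phi$ for some function $\phi$. The infinitesimal unitary motions are the Hamiltonian fields of affine functions and Hermitian forms. Their normal parts correspond exactly to the potentials $\phi$ in
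\[
\mathcal K=\operatorname{span}\{1,\ x_j,\ x_jx_k,\ \cos\vartheta,\ \sin\vartheta,\ x_j\cos\vartheta,\ x_j\sin\vartheta\}.
\]

\begin{lemma}\label{gauge}
\begin{enumerate}
\item[(a)] If $ru\,d\vartheta-y\cdot dx=d\phi$ on $S^1\times\R^{n-1}$, then $G\equiv0$ if and only if $\phi\in\mathcal K$.
\item[(b)] Suppose that, in a ball of radius $10r$ about one of its points, $L_t$ is a graph over each of two cylinders of radius $r$, with $\sum_{k\le4}r^{k-1}|\nabla^kV|\le e$ in both cases. Then the two values of $G$ on the cross-sections through that point differ by at most $Ce^3r^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The condition $G\equiv0$ says that $\nabla_x^2\phi$ is constant and that $\phi_\vartheta$ has only Fourier modes of order $\pm1$. This is equivalent to $\phi\in\mathcal K$.

For (b), scale so that $r=1$. The unitary motions act transitively on axes, so the two cylinders differ by a unitary motion of size $O(e)$. After they are identified by this motion, the two graphs differ by an infinitesimal motion and an error of size $O(e^2)$ in $C^2$. The two cross-sections are a distance $O(e)$ apart. The three expressions squared in $G$ vanish on infinitesimal motions and are $O(e)$ in $C^1$. Hence they change by $O(e^2)$, and $G$ changes by $O(e^3)$.
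\end{proof}

\section{Proof of Theorem \ref{main}}

The proof has three parts. We first show that a small excess decays like a power of $r$. We then use this decay to show that necks persist on a ball of fixed size. Finally, the decay makes the error in \eqref{Gineq} summable, and the maximum principle bounds $\hat A$.

\subsection{Decay of the Excess}

\begin{proposition}\label{decay}
For $\sigma\in(0,1)$ there are $\delta_0$ and $C_0$, depending only on $n$ and $\sigma$, with the following property. Let $\rho\le r(0)$ and $t_*<\min\{T,T_*\}$. Suppose $E\le\delta\le\delta_0$ on $L_t\cap B_\rho(q_*)$ for all $t\le t_*$ with $r(t)\le\rho$. Then for these $t$,
\[
E\le C_0\,\delta\,(r(t)/\rho)^\sigma\qquad\text{on }L_t\cap B_{\rho/2}(q_*).
\]
\end{proposition}
\begin{proof}
Put $d(q,t)=\rho-|q-q_*|-r(t)$, and let $Q$ be the supremum of $E\,(d/r)^\sigma$ over the points with $d>0$ and $t\le t_*$. It is finite because $r\ge r(t_*)$. It suffices to show $Q\le C\delta$. Indeed, $d\ge\rho/4$ on $B_{\rho/2}(q_*)$ when $r\le\rho/4$, and the claim is trivial when $r\ge\rho/4$.

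If no such $\delta_0$ and $C$ exist, there is a sequence of flows with $\delta_i\to0$ and $Q_i/\delta_i\to\infty$. Choose $q_i=F_i(p_i,t_i)$ where the weighted excess is at least $Q_i/2$, and put $e_i=E(q_i,t_i)\in(0,\delta_i]$. Translate and rescale so that $T=0$ and $r(t_i)=1$. Then $d_i:=d(q_i,t_i)\to\infty$. If $t\le t_i$ and $|q-q_i|+r(t)\le d_i/2$, then $d(q,t)\ge d_i/2$, and so
\begin{equation}\label{growth}
E(q,t)\le4e_i\,r(t)^\sigma .
\end{equation}

Apply a unitary motion so that $c(p_i,t_i)=0$ and $\Pi(p_i,t_i)=\{0\}\times\R^{n-1}$. By Lemma \ref{axis}, the flows are graphs $V_i$ over the shrinking cylinder on domains exhausting $S^1\times\R^{n-1}\times(-\infty,-\frac12]$, and $V_i/e_i$ is locally bounded in the spatial $C^4$ norm. By Schauder estimates for \eqref{system}, a subsequence of $V_i/e_i$ converges locally smoothly to a solution $V=(u,y)$ with $\mathcal N=0$. By \eqref{constraints}, the limit has $\bar u=0$ and $ru\,d\vartheta-y\cdot dx=d\phi$.

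Fix $(x,t)$. Over its own axis, the neck through the corresponding cross-section has $G\le Ce_i^2r^{2\sigma-2}$, by \eqref{growth}. By Lemma \ref{gauge}(b), passing to the common axis changes this by $O(e_i^3)$. So the limit satisfies $G\le Cr^{2\sigma-2}$ everywhere, with $C$ independent of $(x,t)$. By Proposition \ref{evolution} and the maximum principle for bounded subsolutions,
\[
\sup_xG(x,-\tfrac12)\le\sup_xG(x,s)\le Cr(s)^{2\sigma-2}\longrightarrow0\qquad\text{as }s\to-\infty .
\]
By Lemma \ref{gauge}(a), $V(\cdot,-\frac12)$ is the normal part of an infinitesimal unitary motion $K$. Moving the axis by $\exp(e_iK)$ now gives $E(q_i,t_i)=o(e_i)$. This contradicts the definition of $e_i$.
\end{proof}

\subsection{Persistence of Necks}

Scale so that $r_0=1$. Let $r_j=2^{-j}$ and define $t_j$ by $r(t_j)=r_j$, so that $t_1=\frac34T$. All statements below concern times less than $T_*$.

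\begin{proposition}\label{persist}
Given $\delta>0$, there is $\varepsilon>0$ such that, under the hypothesis of Theorem \ref{main}, $E\le\delta$ on $L_t\cap B_{10n+9}(q_0)$ for all $t\in[t_1,T)$.
\end{proposition}
\begin{proof}
We may assume $\delta\le\delta_0$, where $\delta_0$ is given by Proposition \ref{decay} with $\sigma=\frac9{10}$. Let $\varepsilon_1$ be given by Lemma \ref{short} for this $\delta$ and $R=10n$. By Proposition \ref{decay} and Lemma \ref{axis}, there is $\Lambda=2^k$ with the following property:
\begin{quote}
($*$) Let $q\in L_t$ and $\Lambda r(t)\le1$. If $E\le\delta$ on $L_s\cap B_{\Lambda r(t)}(q)$ for all $s\le t$ with $r(s)\le\Lambda r(t)$, then $L_t$ is an $\varepsilon_1$-neck of radius $r(t)$ at $q$.
\end{quote}
To see this, put $R'=1/\varepsilon_1$. For $\Lambda\ge40R'$, Proposition \ref{decay} bounds the excess by $C_0\delta(R'/\Lambda)^{9/10}$ in the region where Lemma \ref{axis} requires it. Then take $\Lambda$ large.

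Define $\rho_{k+2}=11n+10$ and $\rho_{j+1}=\rho_j-(\Lambda+n)r_{j-1}$. We claim that for $j\ge k+2$,
\begin{equation}\label{induction}
E\le\delta\quad\text{on }L_t\cap B_{\rho_j}(q_0)\text{ for }t\in[t_1,t_j].
\end{equation}
For $j=k+2$, this follows from Lemma \ref{short} if $\varepsilon$ is small enough. Assume it holds for $j$. Since $\Lambda r_{j-1}\le r_1$, property ($*$) shows that $L_{t_{j-1}}$ is an $\varepsilon_1$-neck at each of its points in $B_{\rho_j-\Lambda r_{j-1}}(q_0)$. Let $t\in[t_j,t_{j+1}]$ and $q\in L_t\cap B_{\rho_{j+1}}(q_0)$. By \eqref{reach}, $q$ lies within $\sqrt n\,r_{j-1}$ of one of these points. Lemma \ref{short} then gives $E(q,t)\le\delta$, which proves \eqref{induction} for $j+1$.

The total loss of radius is at most $(\Lambda+n)2^{-k}\le n+1$, and the proposition follows.
\end{proof}

\subsection{Concluding Argument}

Fix $\delta=\delta(n)$ so small that Proposition \ref{decay} applies with $\sigma=\frac9{10}$ and Lemma \ref{jets} gives $\frac12\le r|H|\le2$. Choose $\varepsilon$ by Proposition \ref{persist}, and small enough for Lemma \ref{short} with $R=10n$.

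If $T_*>t_1$, then $L_{t_1}$ has a point in $B_4(q_0)$. This point subsequently moves a distance at most $1$, and $|H|\ge1/(2r(t))$ along its trajectory. Hence $T_*\le T$.

Proposition \ref{decay}, applied on balls of radius $\rho=\frac12$, gives
\begin{equation}\label{power}
E\le Cr(t)^{9/10}\qquad\text{on }L_t\cap B_{10n+8}(q_0),\quad t\ge t_1 .
\end{equation}
For any other $\sigma<1$, \eqref{power} lets us apply Proposition \ref{decay} again on balls of a small radius $\rho(n,\sigma)$. This gives $E\le C(n,\sigma)r^\sigma$ on $B_{10n}(q_0)$.

It remains to bound $\hat A$. Put $R_j=Dj$, where $D=D(n)\ge10$ is chosen below, and let $j\ge j_0(n)$ be large. Suppose $t\in[t_j,t_{j+1}]$ and $F(p,t)\in B_{10n+6}(q_0)$, and write $r=r(t)$. Apply Lemma \ref{axis} with $R=R_j$, using \eqref{power}. For $s\in[t_{j-1},t]$ and $|x|\le R_jr$, the flow is then a graph over the cylinder with axis $\Pi(p,t)$, where the coordinates are centered at $c(p,t)$. The size of this graph is at most
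\[
CR_j^2(R_jr)^{9/10}\le e:=r^{4/5}.
\]
Let $G_{p,t}(x,s)$ be the function $G$ of this graph, and put $\mathcal G(p,t)=G_{p,t}(0,t)$. Define radii by $\rho'_{j_0}=10n+5$ and $\rho'_{j+1}=\rho'_j-2R_jr_j$. For $j_0$ large, all of them exceed $10n+2$. Let
\[
M_j:=\sup\{\mathcal G(p,t_j):F(p,t_j)\in B_{\rho'_j}(q_0)\}.
\]

Suppose now that $F(p,t)\in B_{\rho'_{j+1}}(q_0)$. On $\{|x|\le R_jr\}\times[t_j,t]$, Lemma \ref{gauge}(b) and \eqref{Gineq} give
\[
G_{p,t}\le C_1r^{-2/5},\qquad G_{p,t}(\cdot,t_j)\le M_j+C_1r^{2/5},\qquad(\partial_s-\Delta_x)G_{p,t}\le C_1r^{2/5}r^{-2},
\]
with $C_1=C_1(n)$. We compare $G_{p,t}$ with
\[
M_j+C_1r^{2/5}\Big(1+\frac{s-t_j}{r^2}\Big)+r\exp\Big(\frac{s-t_j}{r^2}\Big)\sum_{l=1}^{n-1}\cosh\frac{x_l}{r}.
\]
The last term solves the heat equation. On $|x|=R_jr$ it is at least $\frac r2\exp(Dj/\sqrt n)$, which exceeds $C_1r^{-2/5}$ once $D$ is large, since $r\ge2^{-j-1}$. We also have $t-t_j\le2r^2$. The maximum principle therefore yields
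\[
\mathcal G(p,t)\le M_j+Cr_j^{2/5},\qquad\text{and in particular}\qquad M_{j+1}\le M_j+Cr_j^{2/5}.
\]
Since $M_{j_0}\le C$ and $\sum r_j^{2/5}<\infty$, we conclude that $\mathcal G\le C$ on $B_{10n+2}(q_0)$ for all $t\ge t_{j_0}$.

Finally, let $t\in[t_j,t_{j+1}]$ with $j>j_0$, and let $F(p,t)\in B_{10n}(q_0)$. By Lemma \ref{gauge}(b), $G_{p,t}\le C$ on $\{|x|\le r\}\times[t_{j-1},t]$. On the corresponding part of the cylinder, $\nabla_x^2y$ and $r^{-1}\partial_\vartheta\nabla_xy$ thus have bounded mean square. By \eqref{system} and \eqref{error}, they solve the heat equation up to an error $O(e^2r^{-3})$. The local maximum principle for the heat equation bounds both of them at $(p,t)$ by $C+Ce^2r^{-1}=C+Cr^{3/5}$. Then \eqref{hatA} gives $|\hat A|\le C$. For $t_1\le t\le t_{j_0+1}$, the same bound follows from Lemma \ref{jets}. Undoing the scaling proves Theorem \ref{main}. \qed

\end{document}
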